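# Derivation of the Landau–Lifshitz Equation for the Hubbard Chain at Positive Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Landau–Lifshitz equation from the Schrödinger dynamics of the one dimensional Hubbard model. The initial state is a magnetized Gibbs state whose axis varies on the scale of the system. The coupling $U\neq0$, the filling, the temperature and the nonzero magnetization are arbitrary and stay fixed in the limit. No noise is added and no ergodic property of the dynamics is assumed. The limit equation has no damping, and its spin stiffness is given by an exact formula.

## 1 Introduction

We study interacting electrons on the sites $1,\dots,L$ of a chain with open ends. Let $c_x=(c_{x\uparrow},c_{x\downarrow})^T$ be the annihilation operators. The Hubbard Hamiltonian is
$$H=\sum_{x=1}^{L-1}b_x+U\sum_{x=1}^Ld_x,\tag{1}$$
where $U\ne0$ and
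$$b_x=-(c_x^*c_{x+1}+c_{x+1}^*c_x),\qquad d_x=(c_{x\uparrow}^*c_{x\uparrow}-\tfrac12)(c_{x\downarrow}^*c_{x\downarrow}-\tfrac12).$$
The spin at $x$ is $s_x=\frac12c_x^*\tau c_x$, where $\tau=(\tau^1,\tau^2,\tau^3)$ are the Pauli matrices. The total spin $S=\sum s_x$ and the particle number $N$ commute with $H$.

Take a Gibbs state with magnetization $h>0$ per site, and rotate the spin at $x$ so that the local axis becomes $\varphi_0(x/L)\in\mathbb S^2$. We shall show that at time $L^2t$ the state is again locally a Gibbs state with the same parameters. Its axis $\varphi(t,y)$ solves the Landau–Lifshitz equation
$$\partial_t\varphi=D\,\varphi\times\varphi'',\qquad \varphi'(t,0)=\varphi'(t,1)=0,\qquad D=-\frac{h_\partial}{Uh^2}.\tag{2}$$
Primes denote derivatives in $y\in[0,1]$, and $h_\partial$ is the equilibrium magnetization of an end site.

The main difficulty in such a limit is to show that local equilibrium persists. Here the reason is geometric. Regard the magnetization profile as the velocity of a curve in $\mathbb R^3$, whose initial length is $h$. Conservation of energy and entropy prevents the curve from getting longer. A nonlocal symmetry of (1) prevents it from getting shorter. The entropy inequality is therefore saturated, and this forces local equilibrium.

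Transverse spin waves in polarized Fermi systems were predicted by Silin [16], and their nonlinear theory is due to Leggett [11]. For integrable chains at positive temperature, Landau–Lifshitz dynamics of the local axis was proposed by Bulchandani [2] and developed by De Nardis, Gopalakrishnan, Ilievski and Vasseur [4]. See [3] for a review. These arguments are not rigorous.

The rigorous derivations known to us treat large spin or mean field interactions [7], or ferromagnets at zero temperature [12]. The relative entropy method [20] works at positive temperature, but for Hamiltonian systems it requires added noise [14] or an unproved ergodicity assumption [13]. To our knowledge, (2) has not been derived before for itinerant fermions at fixed coupling and positive temperature.

## 2 Formulation of the Problem

### 2.1 Twisted states and the counting functional

A *local observable* is an even polynomial in finitely many $c_x,c_x^*$. We write $a_x$ for the translate of $a$, and sums of translates run over those that fit in the interval under consideration. The Jordan–Wigner transformation identifies the Hilbert space with $(\mathbb C^4)^{\otimes L}$ and keeps local observables local. Reduced states refer to this tensor product.

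Fix $\beta\ge0$, $\mu\in\mathbb R$ and $\gamma>0$. Let $G_L=\beta H-\mu N-\gamma S^3$. We use the following facts about finite range chains, due to Araki [1].

* The pressure $p=\lim L^{-1}\log\operatorname{tr}e^{-G_L}$ exists.
* In the bulk, the Gibbs states converge to a translation invariant state $\omega$ with $\omega(a\,\tilde a_x)\to\omega(a)\omega(\tilde a)$ as $|x|\to\infty$.
* For self-adjoint local $a$, the pressure of $G_L-\vartheta\sum a_x$ is real analytic in $\vartheta$, with derivative $\omega(a)$ at $\vartheta=0$.

Thus $p$ is even, convex, analytic and nonconstant in $\gamma$, and so $h:=\omega(s^3)>0$. The state $\omega$ is invariant under spin rotations about $e_3$. Rotating $e_3$ to $n\in\mathbb S^2$ therefore gives a well defined state $\omega_n$.

**Definition 2.1.** Let $\varphi_0:[0,1]\to\mathbb S^2$ be smooth. A sequence of density matrices $\rho=\rho_L$ is *twisted along $\varphi_0$* if the following two conditions hold. First, for all $f\in C([0,1];\mathbb R^3)$,
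$$\operatorname{tr}\rho\,\Big(\frac1L\sum_xf(x/L)\cdot s_x-h\int_0^1f\cdot\varphi_0\Big)^2\to0.\tag{3}$$
Second, with $\mathcal S(\rho)=-\operatorname{tr}\rho\log\rho$,
$$\operatorname{tr}\rho(\beta H-\mu N)-\mathcal S(\rho)\le(\gamma h-p)L+o(L).\tag{4}$$

We set $\rho_t=e^{-iL^2tH}\rho\,e^{iL^2tH}$ and $\langle X\rangle_t=\operatorname{tr}\rho_tX$.

Divide the chain into $K$ blocks $I=\{x:(l-1)/K<x/L\le l/K\}$. Let $S_I=\sum_{x\in I}s_x$, and define the operator $J_I\ge0$ by $S_I^2=J_I(J_I+1)$.

**Definition 2.2.** The counting functional is
$$\alpha_K(\rho)=h-\frac1L\sum_I\operatorname{tr}\rho J_I .$$

It counts the spin flips per site in excess of the thermal ones, measured in each block relative to the best axis for that block.

### 2.2 The main theorem

Throughout, $|X|^2=X^*X$.

**Theorem 2.3.** *Let $U\neq0$, $\beta\geq0$, $\mu\in\mathbb R$ and $\gamma>0$. Then the limit*
$$h_\partial=\lim_{L\to\infty}\operatorname{tr}(s_1^3e^{-G_L})/\operatorname{tr}e^{-G_L}$$
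*exists. Let $\varphi\in C^\infty([0,t_0]\times[0,1];\mathbb S^2)$ solve (2), and let $\rho$ be twisted along $\varphi_0=\varphi(0,\cdot)$. Then for every local observable $a$ and every $f\in C[0,1]$,*
$$\lim_{L\to\infty}\ \sup_{0\le t\le t_0}\Big\langle\Big|\frac1L\sum_xf(x/L)\,a_x-\int_0^1f(y)\,\omega_{\varphi(t,y)}(a)\,dy\Big|^2\Big\rangle_t=0.\tag{5}$$
*In particular, the magnetization profile converges to $h\varphi(t,\cdot)$.*

**Remark 2.4.**

(a) The rotated Gibbs states of the introduction are twisted; see the paragraph after Lemma 3.2. The twist need not be small.

(b) If $\varphi_0$ extends to a smooth, even, 2-periodic map, then (2) has a smooth solution for all times. Indeed, the periodic problem has a unique global smooth solution [21], and uniqueness preserves evenness.

(c) For $\beta=0$ the Gibbs state is a product state, so $h_\partial=h$ and $D=-1/(Uh)$.

(d) The unitary map $c_{x\downarrow}\mapsto(-1)^xc_{x\downarrow}^*$ reverses the sign of $U$. It sends $s_x$ to the pseudospin with $\eta^3_x=\frac12(c_x^*c_x-1)$ and $\eta_x^+=(-1)^xc^*_{x\uparrow}c^*_{x\downarrow}$. The theorem therefore also describes the coupled motion of the density and the staggered pair amplitude, for pseudospin twists of a Gibbs state away from half filling.

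(e) The proof uses the open ends, the condition $h>0$ and the special symmetry of (1). It gives no rate of convergence.

### 2.3 Skeleton of the proof

1. From the Yangian charge of Uglov and Korepin [19] we build operators that are almost conserved on the time scale $L^2$ (Section 4.1). Their classical limit is the boundary transfer matrix, in the sense of Sklyanin [17], of the Lax operator of (2) found in [18]. The fact that one such charge generates a whole family goes back to Drinfeld [5].
2. These quantities control the length and the smoothness of the magnetization curve (Section 4.2). Here we use the hyperbolic development of a curve, as Hambly and Lyons do in [8].
3. Together with (4), this shows that $\alpha_K$ stays small, and local equilibrium follows (Section 4.3).
4. To find the motion of the curve we test it with iterated line integrals (Section 5). Line integrals are used in a similar way by Jerrard and Smets [9] for vortex filaments. We adjust these observables by a small term whose time derivative cancels the leading error. This technique, like the use of a counting functional, appears in Pickl's derivation of the Gross–Pitaevskii equation [15].
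5. A weak-strong uniqueness argument of standard type, see for example [6], concludes the proof.

## 3 Preliminaries

**Notation.** We write $\delta X=i[H,X]$, and repeated vector indices are summed. Constants $C$ may change from line to line but do not depend on $L$ or $t$. For a block $I$ we put $\bar a_I=|I|^{-1}\sum_{x\in I}a_x$.

Let $\mathcal M=\{m\in L^\infty([0,1];\mathbb R^3):|m|\le\frac12\}$. It is compact and metrizable in the weak-\* topology. A *polynomial* $P$ on $\mathcal M$ and its quantization $\widehat P$ are finite sums of corresponding terms
$$\int g(y_1,\dots,y_k)\,m^{a_1}(y_1)\cdots m^{a_k}(y_k)\,dy,\qquad L^{-k}\sum_{x_1,\dots,x_k}g(x/L)\,s^{a_1}_{x_1}\cdots s^{a_k}_{x_k},$$
with $g$ Riemann integrable. Polynomials are dense in $C(\mathcal M)$.

**Lemma 3.1.** *Every sequence of states has a subsequence along which $\operatorname{tr}\rho\widehat P\to\int P\,d\nu$ for all polynomials $P$, where $\nu$ is a probability measure on $\mathcal M$. We call $\nu$ a limit measure.*

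*Likewise, along a subsequence, the functions $t\mapsto\langle\widehat P\rangle_t$ converge weak-\* in $L^\infty(0,t_0)$ to $\int P\,d\nu_t$, for a measurable family of probability measures $\nu_t$. We call it a limit family.*

*Proof.* For a dyadic interval $E$ let $M_E=L^{-1}\sum_{x/L\in E}s_x$. The components of these operators commute up to $O(1/L)$. Modulo sequences tending to zero in norm, they generate a separable commutative unital $C^*$-algebra.

Under any character the vectors $M_E$ are additive in $E$ and satisfy $|M_E|\le|E|/2$. Hence they equal $\int_Em$ for some $m\in\mathcal M$. Approximating kernels by step functions shows that $\widehat P$ lies in the algebra and has the value $P(m)$. A subsequence of the states converges on the algebra, and the Riesz theorem gives $\nu$. For the second statement, tensor with $C[0,t_0]$ and disintegrate. $\square$

For a state $\rho$ on a block $I$ of $\ell$ sites, the relative entropy per site is
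$$\mathcal F(\rho)=\ell^{-1}\big(\operatorname{tr}\rho G_\ell-\mathcal S(\rho)+\log\operatorname{tr}e^{-G_\ell}\big)\ge0 .$$

**Lemma 3.2.** *For every local $a$ and $\varepsilon>0$ there is a $C$ such that, for all large $\ell$ and all $\rho$,*
$$\operatorname{tr}\rho\,|\bar a_I-\omega(a)|^2\le\varepsilon+C\mathcal F(\rho).$$

*Proof.* We may assume $a=a^*$ and $\omega(a)=0$. By clustering we can choose $k$ such that $q=(k^{-1}\sum_{x=1}^ka_x)^2$ satisfies $\omega(q)\le\varepsilon/2$. The square is operator convex, so $\bar a_I^2\le\bar q_I+C/\ell$. For $\vartheta>0$ the Gibbs variational principle gives
$$\vartheta\operatorname{tr}\rho\bar q_I\le\mathcal F(\rho)+\frac1\ell\log\frac{\operatorname{tr}e^{-G_\ell+\vartheta\ell\bar q_I}}{\operatorname{tr}e^{-G_\ell}} .$$
As $\ell\to\infty$ the last term tends to $\vartheta\omega(q)+O(\vartheta^2)$. Now take $\vartheta$ small. $\square$

We can now justify Remark 2.4(a). By subadditivity of entropy, the restrictions of the Gibbs state to the $K$ blocks have $\mathcal F\to0$. Lemma 3.2 then gives (3) and (4) with $\varphi_0=e_3$. A smooth family of on-site rotations preserves $N$ and $\mathcal S$, and changes each $b_x$ by $O(1/L)$. So the rotated state is twisted.

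Next we recall the charge of [19] and prove the local conservation law that we need. Let
$$j_x=\tfrac i2(c_{x+1}^*\tau c_x-c_x^*\tau c_{x+1}),\qquad Q=\sum_{x<x'}s_x\times s_{x'}+\frac1U\sum_xj_x .$$
Operators that do not fit in the chain, such as $j_0$, $j_L$ and $b_L$, are set to zero. Put $H_x=b_x+Ud_x$ and $g=2/U$.

**Lemma 3.3.** *Let $w_x=gs_x+\frac iU[H_x,j_{x-1}]$ for $1\le x\le L$, and let $w_{L+1}=gs_L$. Then*
$$i[H_x,Q]=w_x-w_{x+1},\qquad\text{and hence}\qquad\delta Q=g(s_1-s_L).\tag{6}$$

*Proof.* The commutators of quadratic operators are
$$i[b_x,s_{x+1}]=-i[b_x,s_x]=j_x,\qquad i[b_x,j_x]=2(s_x-s_{x+1}),\qquad [b_x,j_{x+1}]=-[b_{x+1},j_x].$$
On a single site we have $\{s^a,c\}=\tau^a[d,c]$. For $a=3$ this is immediate, and the other cases follow by rotation. Since $\epsilon_{abc}\tau^b\tau^a=-2i\tau^c$, we obtain for $x'\neq x$
$$\tfrac12\epsilon_{abc}\{s_x^a,c_{x'}^*\tau^bc_x\}=-i[d_x,c_{x'}^*\tau^cc_x].$$
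The operator $i[b_x,s_x\times s_{x+1}]=s_x\times j_x-j_x\times s_{x+1}$ equals its self-adjoint part. The last identity and its adjoint therefore give
$$i[b_x,(s_x\times s_{x+1})^c]=\tfrac12\epsilon_{abc}\{s_x^a+s^a_{x+1},j_x^b\}=-i[d_x+d_{x+1},j_x^c].$$
Moreover, $b_x$ commutes with $s_x+s_{x+1}$, and $d_x$ commutes with all spins. So for $x<L$,
$$i[H_x,Q]=-i[d_x+d_{x+1},j_x]+i[d_x,j_{x-1}+j_x]+\tfrac iU[b_x,j_{x-1}+j_x+j_{x+1}]=w_x-w_{x+1}.$$
For $x=L$ both sides of (6) equal $i[d_L,j_{L-1}]$. $\square$

Finally we need to keep track of the size of nested commutators.

**Definition 3.4.** A sequence of operators $X$ belongs to $\mathcal O_k$ if $X=\sum_{\mathbf x\in\{1,\dots,L\}^k}X_{\mathbf x}$, where each $X_{\mathbf x}$ is even, has norm at most $C$, and is supported within distance $C$ of $\{x_1,\dots,x_k\}$. The larger class $\mathcal B_k$ is defined in the same way with the set $\{1,L,x_1,\dots,x_k\}$. For $k<0$ both classes are $\{0\}$.

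An *ordered polynomial* $P$ of degree $k$ is a linear combination of the integrals
$$\int_{y_1<\dots<y_k}m^{a_1}(y_1)\cdots m^{a_k}(y_k)\,dy .$$
Its coefficients are determined by its values, as one sees by taking $m$ constant on each of $k$ intervals. We put $\operatorname{Op}P=L^k\widehat P\in\mathcal O_k$. Let $\mathcal D^aP$ be the derivative of $P$ in the direction $\kappa^a\times m$, where
$$\kappa^a(y)=e_a\times\Big(\int_0^ym-\int_y^1m\Big).$$
It is an ordered polynomial of degree $k+1$.

**Lemma 3.5.**

(a) *Elements of $\mathcal B_k$ have norm $O(L^k)$. Indices add under products, and*
$$[\mathcal O_k,\mathcal O_l]\subset\mathcal O_{k+l-1},\qquad[\mathcal O_k,\mathcal B_l]\subset\mathcal B_{k+l-1}.$$

(b) *For ordered polynomials $P,\tilde P$ of degrees $k,l$,*
$$\operatorname{Op}P\operatorname{Op}\tilde P-\operatorname{Op}(P\tilde P)\in\mathcal O_{k+l-1},\qquad i[Q^a,\operatorname{Op}P]-\operatorname{Op}\mathcal D^aP\in\mathcal O_k .$$

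*Proof.* (a) Even operators with disjoint supports commute. In a nonzero commutator of two summands, one site index of the first is therefore within bounded distance of an index of the second or, in the case of $\mathcal B_l$, of an end. This removes one free summation. The other claims are clear.

(b) The current part of $Q$ lies in $\mathcal O_1$, so it contributes to the error. The remaining part acts on $s_x$ by
$$s_x\mapsto\Big(e_a\times\Big(\sum_{x'<x}s_{x'}-\sum_{x'>x}s_{x'}\Big)\Big)\times s_x .$$
Expand the product and the commutator. Terms in which two site indices coincide belong to the stated error classes. In the other terms all spins commute. Their coefficients depend only on the order of the sites, and equal those of $P\tilde P$ and $\mathcal D^aP$ respectively. $\square$

## 4 Control of $\alpha_K$

In this section $\rho$ is twisted along an arbitrary smooth $\varphi_0$.

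For matrices $A=(A_1,A_2,A_3)$ and $m\in\mathcal M$, let $W(y,y')$ be the solution of
$$\partial_yW(y,y')=(A\cdot m(y))\,W(y,y'),\qquad W(y',y')=1,\tag{7}$$
and write $W=W(1,0)$. In this section $A=\lambda\tau$ with $\lambda$ real. Then $\det W=1$, and
$$\theta_m(\lambda):=\tfrac12\operatorname{tr}W^*W=\sum_k\lambda^k\theta_k(m)$$
is an everywhere convergent series. Each $\theta_k$ is an ordered polynomial of degree $k$.

### 4.1 Almost conserved quantities

**Proposition 4.1.** *For each $k$ there is a self-adjoint $\Theta_k$ with*
$$\|L^{-k}\Theta_k-\widehat\theta_k\|\le C/L,\qquad\|\delta\Theta_k\|\le CL^{k-3}.$$

*Proof.* We work with formal series $Z=\sum_{k\ge0}\lambda^kZ_k$ of $2\times2$ matrices with operator entries. We say that $Z$ has *order* $q$ if $Z_k\in\mathcal B_{k+q}$ for all $k$, and *bulk order* $q$ if $Z_k\in\mathcal O_{k+q}$ for all $k$. Multiplication by $\lambda$ lowers the order by one.

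In this proof, $\operatorname{tr}$ is the trace over $\mathbb C^2$, $Z^\circ$ is the traceless part, and $Z^\vee=\operatorname{tr}Z-Z$. Put $\mathsf s_x=\tau\cdot s_x$ and $\Omega^a=\tau\cdot(e_a\times S)$, and define
$$\mathcal R^aZ=[\tau^a,Z]-2i\lambda[Q^a,Z]-i\lambda\{\Omega^a,Z\},\qquad\mathcal RZ=(\tau^a\mathcal R^aZ)^\circ .$$
By Lemma 3.5 these maps preserve both kinds of order. Since $\tau^a[\tau^a,Z]=4Z^\circ$, the $k$-th coefficient of $\mathcal RZ$ is $4Z_k^\circ$ plus an expression in $Z_{k-1}$. Induction on $k$ thus gives the following principle.

$(*)$ *Let $X_1,X_2$ be series of bulk order $0$ with constant term $1$. If $\mathcal RZ$ and $\operatorname{tr}(ZX_1^\vee+X_2Z^\vee)$ have order $q$, then so has $Z$. The same holds for bulk order.*

*Step 1: a classical identity.* For any matrix function $M(y)$,
$$\partial_y\big(W(1,y)MW(y,0)\big)=W(1,y)\big(M'+\lambda[M,\tau\cdot m]\big)W(y,0).$$
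Also $\tau\cdot(\kappa^a\times m)=\frac1{2i}[\tau\cdot\kappa^a,\tau\cdot m]$ and $(\tau\cdot\kappa^a)'=-i[\tau^a,\tau\cdot m]$. We insert these in Duhamel's formula for $\mathcal D^aW$, using first $M=\tau\cdot\kappa^a$ and then $M=\tau^a$. This yields
$$[\tau^a,W]=2\lambda\mathcal D^aW+i\lambda\Big\{\tau\cdot\Big(e_a\times\int_0^1m\Big),W\Big\}.$$
Let $\mathsf W=\operatorname{Op}W=(1+\lambda\mathsf s_L)\cdots(1+\lambda\mathsf s_1)$. By Lemma 3.5(b), the series $\mathcal R^a\mathsf W$ and $\mathsf W\mathsf W^\vee-1$ have bulk order $-1$.

*Step 2: a substitute for $\mathsf W$.* The equations
$$\mathcal RX=0,\qquad\operatorname{tr}XX^\vee=2\tag{8}$$
recursively define a series $X$ of bulk order $0$ with constant term $1$. By $(*)$, the difference $X-\mathsf W$ has bulk order $-1$. Hence so do $\mathcal R^aX$ and $XX^\vee-1$.

*Step 3: its time derivative.* We claim that $\delta X-Y$ has order $-3$, where
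$$Y=ig\lambda^2(\mathsf s_LX-X\mathsf s_1).$$
Modulo $\mathcal B_0$ we have
$$2i[Q^a,\mathsf s_L]=-i[\Omega^a,\mathsf s_L],\qquad2i[Q^a,\mathsf s_1]=i[\Omega^a,\mathsf s_1].$$
By the Leibniz rule, modulo order $-1$,
$$\mathcal R^a(\mathsf s_LX)=[\tau^a,\mathsf s_L]X,\qquad\mathcal R^a(X\mathsf s_1)=X[\tau^a,\mathsf s_1].$$
Next, $[s_x^a+\frac12\tau^a,\mathsf s_x]=0$. Together with the product form of $\mathsf W$ this gives, modulo order $-2$,
$$[s_L^a,X]=-\tfrac\lambda2[\tau^a,\mathsf s_L]X,\qquad[s_1^a,X]=-\tfrac\lambda2X[\tau^a,\mathsf s_1].$$
Consequently $\mathcal R^aY=2ig\lambda[s_1^a-s_L^a,X]$ modulo order $-3$. On the other hand, (6) and $\delta S=0$ give exactly
$$\mathcal R^a\delta X=\delta\mathcal R^aX+2ig\lambda[s_1^a-s_L^a,X].$$
By (8), the series $\mathcal R(\delta X-Y)$ therefore has order $-3$.

Differentiating the second equation of (8) gives $\operatorname{tr}(\delta X\,X^\vee+X(\delta X)^\vee)=0$. In $\operatorname{tr}(YX^\vee+XY^\vee)$ we may commute all entries at the cost of order $-3$. What remains is $2ig\lambda^2\operatorname{tr}(\mathsf s_L-\mathsf s_1)=0$. The claim now follows from $(*)$.

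*Step 4.* Let $\sum\lambda^k\Theta_k=\frac12\operatorname{tr}X^*X$. Step 2 and Lemma 3.5 give $\Theta_k-\operatorname{Op}\theta_k\in\mathcal O_{k-1}$. By Step 3, modulo order $-3$,
$$\delta\operatorname{tr}X^*X=\operatorname{tr}(Y^*X+X^*Y)=ig\lambda^2\operatorname{tr}[\mathsf s_1,X^*X].$$
The last trace is a sum of commutators of entries, so the right side has order $-3$ as well. $\square$

### 4.2 Controlling the length and smoothness of the profile

Write $n=m/h$, $r=2\lambda h>0$, and $W(y,0)W(y,0)^*=u_0+\tau\cdot u$. Then
$$u_0'=r\,n\cdot u,\qquad u'=r\,u_0n,\qquad(u_0,u)(0)=(1,0).\tag{9}$$
Since $u_0^2-|u|^2=1$, we can write $u_0=\cosh\sigma$ and $u=v\sinh\sigma$ with $\sigma\ge0$ and $|v|=1$. Where $\sigma>0$,
$$\sigma'=r\,n\cdot v,\qquad v'=r\coth\sigma\,\big(n-(n\cdot v)v\big).\tag{10}$$
Note that $\theta_m(\lambda)=\cosh\sigma(1)$. Let $\sigma_*(r)$ be the value of $\sigma(1)$ for $m=h\varphi_0$, and define
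$$\mathcal K=\{m\in\mathcal M:\ \theta_m=\theta_{h\varphi_0},\ |m|=h\text{ a.e.}\}.$$

**Lemma 4.2.**

(a) *If $\theta_m=\theta_{h\varphi_0}$, then $\int_0^1|m|\ge h$.*

(b) *If $m=hn\in\mathcal K$, then $n\in H^1(0,1)$ and $\|n'\|_2\le\|\varphi_0'\|_2$. In particular $\mathcal K$ is closed.*

(c) *For $m\in\mathcal K$ and $r\to\infty$, we have $\sigma(y)/r\to y$ uniformly. For each $y_0>0$, we have $v\to n$ uniformly on $[y_0,1]$ and weakly in $H^1(y_0,1)$, with $H^1$ bounds that are uniform on $\mathcal K$.*

*Proof.* We first show that $E(r):=2r(r-\sigma_*(r))$ satisfies
$$\limsup_{r\to\infty}E(r)\le\|\varphi_0'\|_2^2.\tag{11}$$
For $m=h\varphi_0$ consider the rank one matrix
$$W(y,0)(1+\tau\cdot\varphi_0(0))W(y,0)^*=q_0(1+\tau\cdot q),\qquad|q|=1 .$$
Then $q_0(1)\le\|W\|^2=e^{\sigma_*}$, and
$$(\log q_0)'=r\,\varphi_0\cdot q,\qquad q'=r\big(\varphi_0-(\varphi_0\cdot q)q\big).$$
The function $\varrho=|q-\varphi_0|$ vanishes at $0$ and obeys
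$$\tfrac12(\varrho^2)'\le|\varphi_0'|\varrho-r\varrho^2(1-\varrho^2/4).$$
For large $r$ this implies $\varrho\le2\|\varphi_0'\|_\infty/r$. Integrating the inequality then gives $r\|\varrho\|_2\le(1+o(1))\|\varphi_0'\|_2$. Since $\sigma_*\ge\log q_0(1)=r-\frac r2\|\varrho\|_2^2$, we obtain (11).

By (10), $\sigma(1)\le r\int|m|/h$. Together with (11) this proves (a).

Now let $m\in\mathcal K$. The function $ry-\sigma(y)$ is nondecreasing, so it lies between $0$ and $E/2r$. Hence $\sigma/r\to y$, and $\sigma\to\infty$ uniformly on $[y_0,1]$. On this interval (10) gives $|n-v|^2=2(r-\sigma')/r$ and $|v'|\le r\coth\sigma\,|n-v|$. Therefore
$$\int_{y_0}^1|n-v|^2\le\frac E{r^2},\qquad\int_{y_0}^1|v'|^2\le(1+o(1))E .$$
This proves (c). The bound in (b) follows from (11) by weak lower semicontinuity, letting $y_0\to0$. Finally, weak-\* convergence within $\mathcal K$ implies uniform convergence, so $\mathcal K$ is closed. $\square$

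### 4.3 Local equilibrium

For a local observable $a$, the function $hn\mapsto\omega_n(a)$ lies in a finite dimensional rotation invariant space of functions on the sphere of radius $h$. It is therefore the restriction of a unique harmonic polynomial $\pi_a$. We define $\pi_a(\bar s_I)$ by symmetric ordering and set
$$\Delta_I(a)=\bar a_I-\pi_a(\bar s_I).$$

**Lemma 4.3.** *For every local $a$ and $\varepsilon>0$ there is a $C$ such that, for each fixed $K$ and uniformly in $t$,*
$$\frac1K\sum_I\big\langle|\Delta_I(a)|^2+(\bar s_I^2-h^2)^2\big\rangle_t\le\varepsilon+C\alpha_K(\rho_t)+o(1).$$

*Proof.* Decompose the Hilbert space of $I$ as $\bigoplus_J\mathbb C^{2J+1}\otimes\mathcal N_J$ according to total spin. Let $\rho_I$ be the reduced state of $\rho_t$, and put
$$\tilde\rho_I=\sum_{J,M}E_{JM}\rho_IE_{JM}^*,\qquad E_{JM}=|J,J\rangle\langle J,M|\otimes1 .$$
The states $\rho_I$ and $\tilde\rho_I$ agree on rotation invariant operators, and $\operatorname{tr}\tilde\rho_IS_I^3=\langle J_I\rangle_t$. There are at most $(|I|+1)^2$ operators $E_{JM}$. Subadditivity, applied to the isometric dilation of this channel, gives
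$$\mathcal S(\rho_I)\le\mathcal S(\tilde\rho_I)+2\log(|I|+1).$$
Also $\mathcal S(\rho_t)\le\sum_I\mathcal S(\rho_I)$, and the left side of (4) is constant in time. Hence
$$\sum_I|I|\mathcal F(\tilde\rho_I)\le\langle\beta H-\mu N\rangle_t-\mathcal S(\rho_t)-\gamma\sum_I\langle J_I\rangle_t+pL+o(L)\le\gamma L\,\alpha_K(\rho_t)+o(L).\tag{12}$$

Let $(a^{(l)})$ be a Hilbert–Schmidt orthonormal basis of the even operators on the support of $a$. The linear map $\Delta_I$ commutes with rotations. So the operator
$$\sum_l|\Delta_I(a^{(l)})|^2+(\bar s_I^2-h^2)^2$$
is rotation invariant, and we may evaluate it in $\tilde\rho_I$.

In each monomial in $\bar s_I$, replace the factors one at a time, starting from the right, by the components of $he_3$. Since $\pi_{a}(he_3)=\omega(a)$, the expectation is at most a constant times
$$\sum_l\operatorname{tr}\tilde\rho_I|\bar a^{(l)}_I-\omega(a^{(l)})|^2+\operatorname{tr}\tilde\rho_I(\bar s_I-he_3)^2 .$$
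Now apply Lemma 3.2 and (12). $\square$

**Proposition 4.4.** *For any $t_L\in[0,t_0]$, every limit measure of $\rho_{t_L}$ is supported in $\mathcal K$. The same holds for almost every member of a limit family. Moreover,*
$$\limsup_{L\to\infty}\sup_{t\le t_0}\alpha_K(\rho_t)\le h\|\varphi_0'\|_2^2K^{-2},\tag{13}$$
*and for every local $a$,*
$$\lim_{K\to\infty}\limsup_{L\to\infty}\sup_{t\le t_0}\frac1K\sum_I\langle|\Delta_I(a)|^2\rangle_t=0 .\tag{14}$$

*Proof.* Let $\nu$ be a limit measure of $\rho_{t_L}$. By Proposition 4.1, the Heisenberg evolution up to time $L^2t_0$ changes $L^{-k}\Theta_k$ by $O(1/L)$ in norm. By (3), the limit measure at time zero is the point mass at $h\varphi_0$. Thus $\int(\theta_k(m)-\theta_k(h\varphi_0))^2d\nu=0$ for all $k$. By Lemma 4.2(a), $\|m\|_1\ge h$ almost surely.

Let $m_K$ be the function obtained by averaging $m$ over each of the $K$ intervals. Since $0\le(S_I^2)^{1/2}-J_I\le\frac12$, polynomial approximation of the square root gives
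$$\alpha_K(\rho_{t_L})\to h-\int\|m_K\|_1\,d\nu .\tag{15}$$
As $K\to\infty$ we have $m_K\to m$ almost everywhere, so the right side has a nonpositive limit. Lemma 4.3 then yields $\iint(|m|^2-h^2)^2\,dy\,d\nu=0$. Hence $\nu(\mathcal K)=1$.

Since $t_L$ was arbitrary, $\limsup_L\sup_t\operatorname{Re}\langle\widehat P\rangle_t\le\max_{\mathcal K}P$ for every real polynomial $P$. As $\mathcal K$ is closed, this proves the statement about limit families.

For $m\in\mathcal K$, Poincaré's inequality and Lemma 4.2(b) give
$$h-\|m_K\|_1\le h^{-1}\|m-m_K\|_2^2\le h\|\varphi_0'\|_2^2K^{-2}.$$
So (13) follows from (15), and (14) follows from Lemma 4.3. $\square$

## 5 The Motion of the Axis

### 5.1 Adjusting the observables

Now let $A_1,A_2,A_3$ be arbitrary square matrices of equal size, and put $B_c=\epsilon_{abc}A_aA_b$. The natural quantization of $W$ is the ordered product of the factors $e^{A\cdot s_x/L}$. The direct bound on its derivative in $t$ is of order $L$. We remove this leading term by setting
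$$T_x=\Big(1-\frac{B\cdot j_x}{2UL^2}\Big)e^{A\cdot s_x/L},\qquad T=T_L\cdots T_1 .$$
Write $T_{>x}=T_L\cdots T_{x+1}$ and $T_{<x}=T_{x-1}\cdots T_1$, with $T_x=1$ outside the chain. Up to $O(1/L)$, these products are the quantized Dyson series of $W(1,x/L)$ and $W(x/L,0)$. The series converge in norm uniformly in $L$, so Lemma 3.1 applies to them.

**Lemma 5.1.** *There is a matrix $O$ of local observables, homogeneous of degree three in $A$ and independent of $L$, such that*
$$L^2\delta T=\frac1U\big(B\cdot s_L\,T-T\,B\cdot s_1\big)+\mathcal J+O(1/L),\qquad\mathcal J=\frac1L\sum_xT_{>x}O_xT_{<x}.\tag{16}$$

*Proof.* Let $\epsilon=1/L$. The operator $H_x$ commutes with all factors of $T$ outside $T_{x+1}T_xT_{x-1}$. Put $\Sigma=A\cdot(s_{x-1}+s_x+s_{x+1})$. Since $[A_a,A_b]=\epsilon_{abc}B_c$,
$$T_{x+1}T_xT_{x-1}=1+\epsilon\Sigma+\tfrac{\epsilon^2}2(\Sigma^2-B\cdot Q_x)+\epsilon^3Z_x+O(\epsilon^4).$$
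Here $Z_x$ is local and cubic in $A$, and $Q_x$ consists of the terms of $Q$ whose indices all lie in $\{x-1,x,x+1\}$. We have $[H_x,\Sigma]=0$ and $[H_x,Q_x]=[H_x,Q]$. By Lemma 3.3,
$$\delta T=\sum_xT_{>x+1}\Big(-\tfrac{\epsilon^2}2B\cdot(w_x-w_{x+1})+i\epsilon^3[H_x,Z_x]\Big)T_{<x-1}+O(\epsilon^3).$$
The terms with $w_1=gs_1$ and $w_{L+1}=gs_L$ give the boundary terms of (16). For $2\le x\le L$, the two terms containing $w_x$ combine to
$$-\tfrac{\epsilon^2}2T_{>x+1}\big(B\cdot w_x\,T_{x-2}-T_{x+1}\,B\cdot w_x\big)T_{<x-2}.$$
The bracket equals $\epsilon\big((B\cdot w_x)(A\cdot s_{x-2})-(A\cdot s_{x+1})(B\cdot w_x)\big)+O(\epsilon^2)$.

Away from the ends, all the cubic terms are translates of one fixed operator. Omitting boundedly many of them, or shifting the indices of the outer products by a bounded amount, changes $\delta T$ by $O(\epsilon^3)$. $\square$

We do not need to compute $O$. Its equilibrium value is fixed by the stationarity of the Gibbs state. Below, $\mathbb E_t$ denotes integration of $m=hn$ against a limit family $\nu_t$.

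**Lemma 5.2.** *For a twisted sequence, along the subsequence defining $\nu_t$,*
$$\langle\mathcal J\rangle_t\to\mathbb E_t\int_0^1W(1,y)\,\omega_{n(y)}(O)\,W(y,0)\,dy\qquad\text{weak-* in }t.\tag{17}$$
*Moreover, the limit $h_\partial$ exists, and for all $n\in\mathbb S^2$,*
$$\omega_n(O)=-\frac{hh_\partial}U\,[B\cdot n,A\cdot n].\tag{18}$$

*Proof.* Move the entries of $O_x$ to the right of $T_{<x}$, at a cost $O(1/L)$. Freeze $T_{>x}$ and $T_{<x}$ within each of the $K$ blocks, at a cost $O(1/K)$. By (14) and the Cauchy–Schwarz inequality, we may then replace the block average of each entry $a$ of $O$ by $\pi_a(\bar s_I)$. Letting $L\to\infty$ and then $K\to\infty$ gives (17).

Now take the Gibbs state with constant axis $n$. It is twisted and stationary, and its limit measure is the point mass at $hn$. So the entries of $T-e^{hA\cdot n}$ and their adjoints tend to zero in mean square. By rotation and reflection symmetry, $\langle s_1\rangle=\langle s_L\rangle=h_Ln$ for a number $h_L$. Hence (16) and (17) give
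$$\frac{h_L}U[B\cdot n,e^{hA\cdot n}]+\int_0^1e^{(1-y)hA\cdot n}\,\omega_n(O)\,e^{yhA\cdot n}dy\to0 .$$
For $n=e_3$ and $A=(\tau^1,\tau^2,\tau^1)$ the commutator is nonzero. Thus $h_L$ converges to a limit $h_\partial$. For general $A$, replace $A$ by $\vartheta A$ in the limiting identity. The coefficient of $\vartheta^3$ gives (18). $\square$

### 5.2 The weak form of the equation

Let $t_L\to t_*\in[0,t_0]$. Pass to a subsequence along which there is a limit family $\nu_t$ and a limit measure $\nu_*$ of $\rho_{t_L}$. Write $\mathbb E_*$ for integration against $\nu_*$.

**Lemma 5.3.** *For every $f\in C^1([0,t_0];H^1((0,1);\mathbb R^3))$,*
$$\mathbb E_*\int f(t_*)\cdot n-\int f(0)\cdot\varphi_0=\int_0^{t_*}\mathbb E_t\int\big(\partial_tf\cdot n-D\,f'\cdot(n\times n')\big)\,dy\,dt.\tag{19}$$

*Proof.* Call a pair $(\Phi,\dot\Phi)$ of bounded measurable functions on $\mathcal K$ *admissible* if, for all $\chi\in C^1[0,t_0]$,
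$$\chi(t_*)\mathbb E_*\Phi-\chi(0)\Phi(h\varphi_0)=\int_0^{t_*}\big(\dot\chi\,\mathbb E_t\Phi+\chi\,\mathbb E_t\dot\Phi\big)dt .$$
Admissibility is preserved under bounded pointwise limits.

*Step 1.* Let $\xi$ be a vector and $\eta$ a covector such that
$$B_c\xi=0\qquad\text{and}\qquad\eta B_cW\xi=0\ \text{ on }\mathcal K,\qquad c=1,2,3.\tag{20}$$
Sandwich (16) between $\eta$ and $\xi$. The term with $s_1$ vanishes. The term with $s_L$ is bounded by $C\sum_c\langle|\eta B_cT\xi|^2\rangle_t^{1/2}$, which tends to zero uniformly in $t$ by Proposition 4.4. By Lemma 5.2, the pair
$$\Phi=\eta W\xi,\qquad\dot\Phi=-\frac{hh_\partial}U\int_0^1\eta\,W(1,y)[B\cdot n,A\cdot n]W(y,0)\,\xi\,dy\tag{21}$$
is admissible.

*Step 2.* We now choose $A$. Fix $r>0$, $e\in\mathbb R^3$, and a polynomial $F$ with $F'(\cosh\sigma_*(r))=0$. On $\mathbb R^5$, with coordinates $(u_0,u,z)$, consider the vector fields
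$$V_a=r(u_a\partial_{u_0}+u_0\partial_{u_a})+F(u_0)\,e^a\partial_z ,$$
where $e^a$ are the components of $e$. Let $\mathcal V$ be the finite dimensional space spanned by $z$ and the polynomials in $(u_0,u)$ of degree at most $\deg F$. Each $V_a$ maps $\mathcal V$ into the subspace of functions that do not depend on $z$.

Let $A_a=h^{-1}V_a^T$, acting on $\mathcal V^*$. Let $\xi$ be evaluation at $(1,0,0)$, and let $\eta$ be pairing with the function $z$. Then $W(y,0)\xi$ is evaluation at the point $(u_0,u,z)(y)$, where $(u_0,u)$ solves (9) and $z'=F(u_0)\,e\cdot n$. The covector $\eta W(1,y)$ is an element of $\mathcal V$ whose $z$-derivative is $1$.

A direct computation gives $B=-h^{-2}\tilde B^T$ with
$$\tilde B=r^2\,u\times\nabla_u+rF'(u_0)\,(u\times e)\,\partial_z .$$
This field vanishes at $u=0$. On $\mathcal K$, its $z$-component also vanishes at the endpoint, because $u_0(1)=\cosh\sigma_*$. So (20) holds.

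For a fixed vector $n$, rotations of $u$ about $n$ commute with $n\cdot V$. Therefore
$$[n\cdot V,n\cdot\tilde B]=r^2F''(u_0)\,(n\cdot u)\,e\cdot(n\times u)\,\partial_z .$$
Since $[B\cdot n,A\cdot n]=-h^{-3}[n\cdot V,n\cdot\tilde B]^T$, the pair (21) becomes
$$\Phi=\int_0^1F(u_0)\,e\cdot n,\qquad\dot\Phi=-D\,r^2\int_0^1F''(u_0)\,(n\cdot u)\,e\cdot(n\times u).\tag{22}$$
By approximation, (22) is admissible for every $F\in C^2[1,\cosh r]$ with $F'(\cosh\sigma_*)=0$.

*Step 3.* Let $\phi$ be smooth on $[0,1]$, with $\phi'$ compactly supported in $(0,1)$. For large $r$ we may take $F(\cosh\sigma)=\phi(\sigma/r)$. Then
$$\sinh^2\!\sigma\;F''=r^{-2}\phi''-r^{-1}\coth\sigma\;\phi'.$$
By (10), $r\,n\times v=-\tanh\sigma\;v\times v'$. Hence
$$\dot\Phi=-D\int_0^1\Big(\phi'(\sigma/r)-\frac{\tanh\sigma}r\phi''(\sigma/r)\Big)(n\cdot v)\,e\cdot(v\times v')\,dy .$$
Since $\sigma/r\le y$, the integrand vanishes on a fixed neighborhood of $y=0$. By Lemma 4.2(c), as $r\to\infty$ the pair $(\Phi,\dot\Phi)$ converges boundedly to
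$$\Big(\int\phi\,e\cdot n,\ -D\int\phi'\,e\cdot(n\times n')\Big).$$
This proves (19) for $f=\chi(t)\phi(y)e$. Such functions span a dense subspace of $C^1([0,t_0];H^1)$. Both sides of (19) are continuous on this space by Lemma 4.2(b). $\square$

### 5.3 Proof of the Theorem

The existence of $h_\partial$ was shown in Lemma 5.2. It suffices to prove (5) along times $t_L\to t_*$ and a subsequence as in Section 5.2.

Let $\psi=n-\varphi(t)$, and define
$$\Gamma(t)=1+\|\varphi_0'\|_2^2+\mathbb E_t\int n\cdot(\varphi''-\varphi).$$
Define $\Gamma_*$ in the same way, using $\mathbb E_*$ and $\varphi(t_*)$. Smooth solutions of (2) conserve $\|\varphi'\|_2$, and $\|n'\|_2\le\|\varphi_0'\|_2$ on $\mathcal K$. Integration by parts therefore gives
$$\Gamma(t)\ge\tfrac12\mathbb E_t\big(\|\psi\|_2^2+\|\psi'\|_2^2\big),\tag{23}$$
and likewise for $\Gamma_*$.

Apply (19) with $f=\chi(t)(\varphi''-\varphi)$. It shows that $\Gamma$ agrees almost everywhere with a Lipschitz function on $[0,t_*]$, whose endpoint values are $0$ and $\Gamma_*$.

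To compute the derivative of this function we use $\partial_t\varphi=D(\varphi\times\varphi')'$ and integrate by parts. All boundary terms vanish, because $\varphi'=\partial_t\varphi'=0$ at the ends. We find
$$\int\big(\partial_t\varphi\cdot n-D\varphi'\cdot(n\times n')\big)=-D\int\varphi'\cdot(\psi\times\psi')$$
and
$$\begin{aligned}\int\big(\partial_t\varphi''\cdot n-D\varphi'''\cdot(n\times n')\big)&=-D\int\big(\varphi'''\cdot(\psi\times n')+\psi'\cdot(\varphi'\times\varphi'')\big)\\&=-D\int\varphi'''\cdot(\psi\times\psi').\end{aligned}$$
Thus, by (23),
$$\dot\Gamma=D\,\mathbb E_t\int(\varphi'-\varphi''')\cdot(\psi\times\psi')\le C\,\Gamma .$$
Grönwall's inequality gives $\Gamma_*=0$. So $\nu_*$ is the point mass at $h\varphi(t_*)$.

Finally, let $a$ be local and $f\in C[0,1]$. Let $f_I$ be the value of $f$ at the right endpoint of the interval corresponding to $I$. By (14), the operator $L^{-1}\sum_xf(x/L)a_x$ differs from $K^{-1}\sum_If_I\,\pi_a(\bar s_I)$ by an error that vanishes in mean square as $L\to\infty$ and then $K\to\infty$.

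The second operator is, up to $o(1)$, the quantization of a polynomial. In the states $\rho_{t_L}$ it therefore converges in mean square to the value of that polynomial at $h\varphi(t_*)$. As $K\to\infty$, this value tends to $\int f(y)\,\omega_{\varphi(t_*,y)}(a)\,dy$. This proves (5). $\square$
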